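\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F_q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Extension theorems in odd dimensions]{Extension theorems beyond the
Tomas--Stein exponent for quadratic surfaces in odd dimensions over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve the Tomas--Stein theorem of Iosevich and Koh for every non-degenerate
quadratic surface in $\F^d$, where $d\ge3$ and $q$ are odd. If the surface contains no
affine subspace of dimension $(d-1)/2$, we prove the $L^2\to L^r$ extension estimate for
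$r\ge(2d+4)/d$. If it contains one, we determine all bounded $L^p\to L^r$ estimates in the
same range of $r$. For surfaces of the first kind we also find the sharp $p$ whenever
$r>(2d+10)/(d+1)$. The method applies to paraboloids as well. The main tools are a
convolution identity of Pham and Xue, Deligne's theorem on weights, and a reduction to
three dimensions along random isotropic subspaces.
\end{abstract}

\maketitle

\section{Introduction}
Given a surface $S$ with a measure $d\sigma$, the extension problem asks when the map
$f\mapsto\widehat{fd\sigma}$ is bounded from $L^p(S,d\sigma)$ to $L^r$. Mockenhaupt and
Tao \cite{MT} carried this question from Euclidean space to finite fields, and Iosevich and
Koh \cite{IK} proved the Tomas--Stein estimate for all non-degenerate quadratic surfaces
in that setting. Here we go below their exponent in every odd dimension. We first fix
notation, following \cite{IK}.

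Let $\F$ be a field with an odd number $q$ of elements, $\chi$ a non-trivial additive
character, and $\eta$ the quadratic character, with $\eta(0)=0$. A set is identified with
its characteristic function. Let $Q$ be a non-degenerate quadratic form on $\F^d$, and let
$\langle x,y\rangle$ be the symmetric bilinear form with $\langle x,x\rangle=Q(x)$. Put
\[ S_t=\{x\in\F^d:Q(x)=t\},\qquad t\in\F. \]
A \emph{non-degenerate quadratic surface} is a set $S_j$ with $j\ne0$. For a function $f$
on $S_j$ we write
\[ \widehat{fd\sigma}(m)=\frac1{\#S_j}\sum_{x\in S_j}\chi(-x\cdot m)f(x),\qquad
\|f\|_p^p=\frac1{\#S_j}\sum_{x\in S_j}|f(x)|^p. \]
Norms for counting measure are written $\|\cdot\|_{\ell^r}$, and $\|M\|$ is the $\ell^2$
operator norm of a matrix $M$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ depends
only on $d$ and the exponents involved, and $X\approx Y$ means $X\lesssim Y\lesssim X$.

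\subsection{Earlier work and main results}
Let $R^*(p\to r)$ be the least constant for which
\[ \|\widehat{fd\sigma}\|_{\ell^r}\le R^*(p\to r)\|f\|_p \]
for all $f$, and let $k$ be the largest dimension of an affine subspace contained in
$S_j$. Testing on the constant function and on such a subspace shows that
$R^*(p\to r)\lesssim1$ is possible only if
\begin{equation}\label{necessary}
r\ge\frac{2d}{d-1}\quad\text{and}\quad r\ge\frac{d-k}{d-1-k}\,p',\qquad p'=\frac p{p-1}.
\end{equation}
The extension conjecture asserts that these conditions are sufficient. The main theorem of
\cite{IK} is
\begin{equation}\label{TS}
R^*\Big(2\to\frac{2d+2}{d-1}\Big)\lesssim1.
\end{equation}
When $d$ is even we have $k=(d-2)/2$, and Pham and Xue \cite{PX1} recently replaced the
exponent in \eqref{TS} by the sharp value $(2d+4)/d$.

From now on $d=2n+1\ge3$. For $x\in S_j$, the affine subspace $x+U$ lies in $S_j$ exactly
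when $U$ is a totally isotropic subspace of $x^\perp$. So there are two cases. We call
$S_j$ \emph{hyperbolic} if $\eta((-1)^nj\det Q)=1$, and then $k=n$. Otherwise we call
$S_j$ \emph{elliptic}, and then $k=n-1$.

In the hyperbolic case \eqref{TS} is sharp for $p=2$, and it gives the conjecture for
$r\ge(2d+2)/(d-1)$. In the elliptic case the conjecture predicts
\begin{equation}\label{conjecture}
R^*\Big(2\to\frac{2d+6}{d+1}\Big)\lesssim1.
\end{equation}
For elliptic spheres, Pham and Xue \cite{PX2} proved the conjecture for $r\ge4$, improving
on \cite{KPV,KP}; see \cite[Section 1.1]{PX2} for results about special classes of
functions. As far as we know, no uniform estimate with $r<(2d+2)/(d-1)$ was available for
any $S_j$ in odd dimension, whatever the value of $p$. Our first theorem improves
\eqref{TS} in the one case where the best $L^2$ exponent is still unknown.

\begin{theorem}\label{Main1}
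Let $d\ge3$ be odd and let $S_j$ be elliptic. If $r\ge\frac{2d+4}{d}$, then
\[ R^*(2\to r)\lesssim1. \]
\end{theorem}

For hyperbolic surfaces we prove the full conjecture in the same range of $r$.

\begin{theorem}\label{Main2}
Let $d\ge3$ be odd, let $S_j$ be hyperbolic, and let $r\ge\frac{2d+4}{d}$. Then
\[ R^*(p\to r)\lesssim1\quad\text{if and only if}\quad r\ge\frac{d+1}{d-1}\,p'. \]
\end{theorem}

In three dimensions, the bound for $R^*(2\to4)$ is thus replaced by a bound for
$R^*(2\to10/3)$ or $R^*(5/2\to10/3)$, according to the type of the surface. For elliptic
surfaces with $d\ge5$, the next theorem enlarges the range $r\ge4$ of \cite{PX2}.

\begin{theorem}\label{Main3}
Let $d\ge5$ be odd, let $S_j$ be elliptic, and let $r>\frac{2d+10}{d+1}$. Then
\[ R^*(p\to r)\lesssim1\quad\text{if and only if}\quad r\ge\frac{d+3}{d+1}\,p'. \]
\end{theorem}

The argument also works for the paraboloid $P=\{(x',Q'(x')):x'\in\F^{d-1}\}$ attached to
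a non-degenerate form $Q'$, where it becomes elementary.

\begin{theorem}\label{Main4}
Let $d\ge3$ be odd. For $P$ we have $R^*(p\to r)\lesssim1$ whenever $r\ge\frac{2d+4}d$ and
$r\ge\frac{d+1}{d-1}p'$. If $d=3$ and $Q'$ is anisotropic, then $R^*(2\to10/3)\lesssim1$.
\end{theorem}

For the hyperbolic paraboloid in $\F^3$ this moves Lewko's point $(9/4,18/5)$ on the
critical line \cite{L1} to $(5/2,10/3)$. The anisotropic $L^2$ estimate was known for
$r>32/9$ over general fields \cite{L2} and for $r>10/3$ over prime fields \cite{L3,MX}.

We do not prove \eqref{conjecture}, and we do not claim that Theorem \ref{Main1} is sharp.
We do show that \eqref{conjecture} for $d=3$ implies \eqref{conjecture} for all odd $d$
(Corollary \ref{conditional}).

\subsection{Outline of the paper}
The closest earlier work is \cite{PX1}. The matrices $B_v$ of Section 2 and the identity
\eqref{identity} appear there, with a slightly different centering. In even dimensions
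Pham and Xue bound these matrices by means of Weil operators and Drinfeld's theorem. In
Section 2 we bound them in odd dimensions, for $v$ outside three quadrics, using the Weil
representation and a direct cohomological argument. In odd dimensions the exceptional $v$
can carry a real obstruction. Section 3 controls their contribution in terms of
$\|f\|_\infty$ and proves Theorem \ref{Main2}. Section 4 proves Theorem \ref{Main1}, first
for $d=3$ and then by reduction to that case. Section 5 contains the proofs of Theorems
\ref{Main3} and \ref{Main4}.

\section{Bounds on exponential sums and a matrix estimate}
We begin with the known results that we need. The first is the decay estimate of \cite{IK},
which in odd dimensions also holds for radius zero.

\begin{lemma}\label{decay}
For every $t\in\F$, convolution with $S_t-q^{-1}$ has norm at most $2q^n$ on
$\ell^2(\F^d)$. Moreover $\#S_t\approx q^{2n}$, $\#S_0=q^{2n}$, and
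$\#(S_j\cap(S_t+u))\le2q^{2n-1}$ for $u\ne0$.
\end{lemma}
\begin{proof}
Write $S_t(x)-q^{-1}=q^{-1}\sum_{s\ne0}\chi(s(Q(x)-t))$. Completing the square gives
\[ \Big|\sum_x(S_t(x)-q^{-1})\chi(-x\cdot m)\Big|
=q^{n-\frac12}\Big|\sum_{s\ne0}\eta(s)\chi(-ts+b/s)\Big|, \]
where $b$ depends on $m$. The last sum is a Sali\'e sum, of modulus at most $2q^{1/2}$.
For $m=0$ we have $b=0$, and the modulus is $q^{1/2}$ if $t\ne0$ and $0$ if $t=0$. Finally,
$S_j\cap(S_t+u)$ lies in a hyperplane, on which $Q-j$ is a polynomial of degree two.
\end{proof}

In particular, Plancherel's theorem gives
\begin{equation}\label{plancherel}
\|\widehat{fd\sigma}\|_{\ell^2}^2\approx q\|f\|_2^2.
\end{equation}

Next, fix a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$.
Sheaves are constructible $\overline{\mathbb Q}_\ell$-sheaves, and complexes are bounded.
Part (a) below is the Grothendieck--Lefschetz trace formula, and (b) is
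\cite[Th\'eor\`eme 3.3.1]{De}. Part (c) is proved in \cite[Sections 6 and 7]{QST}; see in
particular Theorem 6.8 there.

\begin{theorem}\label{sheaves}
Let $\varphi$ be a morphism of embedded quasi-projective varieties over $\F$.
\begin{itemize}
\item[(a)] The trace function of $R\varphi_!\cF$ is obtained by summing that of $\cF$ over
the rational points of the fibres of $\varphi$.
\item[(b)] If a sheaf $\cF$ is mixed of weights $\le w$, then $R^i\varphi_!\cF$ is mixed
of weights $\le w+i$.
\item[(c)] Each complex $\cF$ has a complexity $\mathbf c(\cF)$, depending only on its base
change to $\overline{\mathbb F}_q$, such that
\[ \mathbf c(\cF\otimes\cG)\le C\mathbf c(\cF)\mathbf c(\cG),\quad
\mathbf c(\varphi^*\cF)\le C\mathbf c(\cF),\quad
\mathbf c(R\varphi_!\cF)\le C\mathbf c(\cF). \]
Here $C$ depends only on the number of variables and on the number and degrees of the
polynomials defining the varieties and $\varphi$. On a point, $\mathbf c$ is the total
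dimension of the cohomology. Kummer sheaves on $\mathbb G_m$ have complexity bounded by an
absolute constant.
\end{itemize}
\end{theorem}

Let $K$ denote either $\F\times\F$ or $\mathbb F_{q^2}$, with its involution
$z\mapsto\bar z$. Every non-degenerate quadratic plane is isometric to one of these two
algebras with the form $z\bar z$. The following theorem describes the Weil representation.
For planes see \cite{Ta} and \cite[Section 4.1]{Bu}. The general case follows by taking
tensor products.

\begin{theorem}\label{weil}
Let $(V,Q)$ be a non-degenerate quadratic space of dimension $2n$ over $\F$. There are a
sign $\pm$ and a unitary representation $\omega_V$ of $SL_2(\F)$ on $\ell^2(V)$ in which
$u_b=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and
$w_t=\left(\begin{smallmatrix}0&t\\-1/t&0\end{smallmatrix}\right)$ act by
\[ \omega_V(u_b)\phi(x)=\chi(bQ(x))\phi(x),\qquad
\omega_V(w_t)\phi(x)=\pm q^{-n}\sum_{y\in V}\chi(2t\langle x,y\rangle)\phi(y). \]
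Every irreducible representation of $SL_2(\F)$ occurs in $\omega_K$ for at least one of
the two planes $K$.
\end{theorem}

For $v\in\F^d$ define the matrix
\[ B_v(x,y)=S_j(x+y-v)-q^{-1},\qquad x,y\in S_j. \]
Lemma \ref{decay} gives $\|B_v\|\le2q^n$ for every $v$. The purpose of this section is to
gain a factor $q^{1/2}$ for most $v$.

\begin{lemma}\label{key}
If $Q(v)\notin\{0,j,9j\}$, then $\|B_v\|\lesssim q^{n-\frac12}$.
\end{lemma}

Fix such a $v$ and put $c=j/Q(v)$, so that $c\ne0$, $c\ne1$ and $9c\ne1$. Define
\begin{align*}
\nu(\alpha)&=c-\alpha^2,\\
L(\alpha,\beta)&=\nu(\alpha+\beta-1)-\nu(\alpha)-\nu(\beta)=1-c-2(\alpha-1)(\beta-1).
\end{align*}
We note that
\begin{equation}\label{nondeg}
\nu(\alpha),\ \nu(\beta)\ \text{and}\ L(\alpha,\beta)\ \text{have no common zero.}
\end{equation}
Indeed, otherwise $\alpha$, $\beta$ and $\alpha+\beta-1$ would all be square roots of $c$,
which forces $c=1$ or $9c=1$. Expanding, we also find that
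$\Delta=L(\alpha,\beta)^2-4\nu(\alpha)\nu(\beta)$ satisfies
\begin{equation}\label{disc}
\Delta=(1+c-2\beta)(2\alpha+\beta-1)^2+(c-\beta^2)(1-3c-2\beta).
\end{equation}

\subsection{Matrices in one variable}
Let $U$ be the open subset $\nu\ne0$ of the affine line, and let
$T=\{z\in K:z\bar z=1\}$. For a character $\theta$ of $K^*$ and $\alpha,\beta\in U(\F)$, put
\[ H_\theta(\alpha,\beta)=
\sum_{\substack{w\in K:\ w\bar w=\nu(\alpha)\nu(\beta)\\ w+\bar w=L(\alpha,\beta)}}\theta(w). \]

\begin{lemma}\label{onevariable}
Let $H$ be the matrix $\eta(\Delta(\alpha,\beta))$, or a matrix $H_\theta$ with $\theta$
non-trivial on $T$. Then $\|H\|\lesssim q^{1/2}$.
\end{lemma}
\begin{proof}
We realize $H$ as a cohomological transform, in the sense of \cite{FKM}, and iterate it.

\emph{Step 1: the kernel.} In the first case let $\cK$ be the Kummer sheaf
$\cL_\eta(\Delta)$ on $U\times U$, extended by zero. In the second case let $\cL_\theta$ be
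the rank one sheaf with trace function $\theta$ on the torus
$\mathrm{Res}_{K/\F}\mathbb G_m$. The equations in the definition of $H_\theta$ define a
finite cover $\pi$ of $U\times U$ of degree two, and we let $\cK=\pi_*\cL_\theta(w)$.

Over $\overline{\mathbb F}_q$ the torus is $\mathbb G_m^2$, the cover is
\[ w_1w_2=\nu(\alpha)\nu(\beta),\qquad w_1+w_2=L(\alpha,\beta), \]
and $\cL_\theta=\cL_1(w_1)\otimes\cL_2(w_2)$ for two Kummer sheaves $\cL_1,\cL_2$. Since
$\theta$ is non-trivial on $T$, the sheaf $\cL_\theta$ is geometrically non-trivial on the
subtorus $w_1w_2=1$. Hence $\cL_1\not\cong\cL_2$.

In both cases $\cK$ has weights $\le0$, bounded complexity, and trace function $H$.

\emph{Step 2: the generic fibre.} Let $\beta$ be transcendental, let $\Omega$ be an
algebraic closure of $\F(\beta)$, and let $\cK_\Omega$ be the resulting sheaf on
$U_\Omega$. We claim that
\begin{equation}\label{vanishing}
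H^2_c(U_\Omega,\cG\otimes\cK_\Omega)=0\quad\text{for every sheaf $\cG$ on $U$ over $\F$.}
\end{equation}

By \eqref{disc}, $\Delta$ has two simple roots in $\alpha$, with sum $1-\beta$. One of
them, say $\alpha_*$, is therefore transcendental. The sheaf $\cK_\Omega$ is ramified at
$\alpha_*$. This is clear in the first case. In the second it holds because
$(w_1-w_2)^2=\Delta$, so that $\pi$ is ramified over $\alpha_*$, while $\cL_\theta$ is
lisse there.

Next, $\cK_\Omega$ is irreducible on its lisse locus. Only the second case needs proof.
There $\cK_\Omega$ is induced from a connected double cover, so it suffices to show that
$\cL_\theta$ differs from its conjugate under $w_1\leftrightarrow w_2$. Their quotient is
the pullback of $\cL_1\otimes\cL_2^{-1}$ by $w_1/w_2$. As $c\ne1$, we have
$L(\sqrt c,\beta)\ne0$. So the completed cover has a point over $\alpha=\sqrt c$ at which
$w_2$ is a unit and $w_1$ has a simple zero. The quotient is ramified at this point, and
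hence is non-trivial.

If the group in \eqref{vanishing} were non-zero, there would be a non-zero map
$\cG\to\cK_\Omega^\vee$ on a dense open set where both sheaves are lisse. By irreducibility
it would be surjective. But $\cG$ is unramified at the transcendental point $\alpha_*$, and
$\cK_\Omega^\vee$ is not. This proves \eqref{vanishing}.

\emph{Step 3: iteration.} The matrix $H$ is symmetric, so its adjoint $H^*$ is a matrix of
the same kind, with $\bar\theta$ in place of $\theta$. Let $\cK_m$ be the sheaf attached to
$H$ for even $m$ and to $H^*$ for odd $m$. Fix $\alpha_0\in U(\F)$, let $\cF_0$ be the
skyscraper sheaf at $\alpha_0$, and put
\[ \cF_{m+1}=Rp_{2!}(p_1^*\cF_m\otimes\cK_m), \]
where $p_1,p_2:U\times U\to U$ are the projections. The trace function of $\cF_m$ is the
row $\alpha_0$ of the product $HH^*H\cdots$ of $m$ factors.

We claim that $\cH^i(\cF_m)=0$ for $i>m$, that $\cH^m(\cF_m)$ has finite support, and that
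$\cH^i(\cF_m)$ has weights $\le i$. This is true for $m=0$. To pass from $m$ to $m+1$, use
the spectral sequence
\[ E_2^{a,b}=R^ap_{2!}(p_1^*\cH^b(\cF_m)\otimes\cK_m)\Longrightarrow\cH^{a+b}(\cF_{m+1}). \]
Its terms vanish unless $a\le2$ and $b\le m$. For $b=m$ they vanish unless $a=0$, because
$\cH^m(\cF_m)$ has finite support. So the only term with $a+b>m$ is $E_2^{2,m-1}$. Its
generic stalk is zero by \eqref{vanishing}, so it has finite support. The bound on the
weights follows from Theorem \ref{sheaves}(b), and the claim is proved.

By Theorem \ref{sheaves}(c), each stalk of $\cF_m$ has total dimension at most $C^{m+1}$,
with $C$ absolute. Hence every entry of the product of $m$ factors has modulus at most
$C^{m+1}q^{m/2}$. Taking $m=2l$, we get
\[ \|H\|^{2l}\le\operatorname{tr}\big((HH^*)^l\big)\le C^{2l+1}q^{l+1}. \]
Now take $2l$-th roots and let $l\to\infty$.
\end{proof}

\subsection{Matrices on a quadratic plane}
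For a non-degenerate quadratic space $(V,Q)$ of even dimension, let
$\Sigma_V=\{(\alpha,z)\in\F\times V:Q(z)=\nu(\alpha)\}$. Let $M_V$ be the matrix on
$\Sigma_V$ whose entry at $((\alpha,z),(\beta,z'))$ is $1$ if
$2\langle z,z'\rangle=L(\alpha,\beta)$ and $0$ otherwise. Let $D_V$ be obtained by
subtracting $q^{-1}$ from every entry of $M_V$.

\begin{lemma}\label{planar}
For both planes $K$ we have $\|D_K\|\lesssim q^{1/2}$.
\end{lemma}
\begin{proof}
There are at most $2q$ points of $\Sigma_K$ over each $\alpha$. We first show that the rows
with $\nu(\alpha)=0$ form a matrix of norm $O(q^{1/2})$. The constant $q^{-1}$ on these rows
has Hilbert--Schmidt norm $O(q^{1/2})$, so it is enough to consider $M_K$.

If $\nu(\alpha)=0$ then $\alpha\ne1$, so $L(\alpha,\beta)=0$ for exactly one $\beta$. Thus
the row $(\alpha,0)$ has at most $2q$ non-zero entries. There are at most two such rows, and
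we may discard them and the corresponding columns.

For $z\ne0$, the line $\{z':2\langle z,z'\rangle=L(\alpha,\beta)\}$ meets the conic
$Q(z')=\nu(\beta)$ in at most two points. Otherwise it would lie in the conic, and so be an
isotropic line through the origin. Then $\nu(\beta)=L(\alpha,\beta)=0$. Also $z$ would be
orthogonal to this line and hence lie on it, so $\nu(\alpha)=0$, contrary to
\eqref{nondeg}. Thus each block $(\alpha,\beta)$ has at most two ones in each row and
column, and has norm at most $2$. The $q$ blocks with a given $\alpha$ together have norm at
most $2q^{1/2}$, as required.

By symmetry, it remains to bound the part of $D_K$ with $\alpha,\beta\in U(\F)$. The group
$T$ acts simply transitively on the fibre over each such $\alpha$. Extend each character of
$T$ to a character $\theta$ of $K^*$, extending the trivial character trivially. Our
function space is the orthogonal sum, over these $\theta$, of the spaces of functions
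$\phi(\alpha)\theta(z)$. The substitution $w=\bar zz'$ shows that $M_K$ acts on such a
space by
\[ \phi\longmapsto\theta(\nu(\alpha))^{-1}\sum_\beta H_\theta(\alpha,\beta)\phi(\beta). \]
If $\theta\ne1$, the constant matrix acts as zero, and Lemma \ref{onevariable} applies. If
$\theta=1$, then $H_1=1\pm\eta(\Delta)$ and $\#T=q\mp1$, with the upper signs for
$K=\F\times\F$. So $D_K$ acts by the matrix $\pm(\eta(\Delta)+q^{-1})$, and Lemma
\ref{onevariable} applies again.
\end{proof}

\subsection{Proof of Lemma \ref{key}}
Dividing $Q$ and $j$ by $Q(v)$, we may assume that $Q(v)=1$ and $j=c$. Let $V=v^\perp$, and
write $x=\alpha v+z$ and $y=\beta v+z'$ with $z,z'\in V$. Then $x\in S_j$ means
$Q(z)=\nu(\alpha)$. For $x,y\in S_j$, the condition $x+y-v\in S_j$ means
$2\langle z,z'\rangle=L(\alpha,\beta)$. Thus $B_v=D_V$.

In the group algebra of $SL_2(\F)$ put $e_s=q^{-1}\sum_b\chi(-bs)u_b$, and form the
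$q\times q$ matrix
\[ X(\alpha,\beta)=\sum_{t\ne0}\chi(-tL(\alpha,\beta))\,e_{\nu(\alpha)}\,w_t\,e_{\nu(\beta)}. \]
By Theorem \ref{weil}, $\omega_V(e_s)$ is multiplication by the characteristic function of
$\{Q=s\}$. Hence the operator $\omega_V(X)$ on $\ell^2(\F\times V)$ is $\pm q^{1-n}D_V$,
extended by zero. In the same way $\omega_K(X)$ is $\pm D_K$, extended by zero. The norm of
$X$ in a unitary representation is the largest of its norms in the irreducible
constituents. Each of these occurs in some $\omega_K$, so Lemma \ref{planar} gives
\[ \|B_v\|=q^{n-1}\|\omega_V(X)\|\le q^{n-1}\max_K\|D_K\|\lesssim q^{n-\frac12}. \]
This proves Lemma \ref{key}.

\section{Proof of the estimate on the critical line (Theorem \ref{Main2})}
We shall estimate the mass of $\widehat{fd\sigma}$ on an arbitrary set. The following lemma
converts such estimates into $\ell^r$ bounds without any logarithmic loss.

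\begin{lemma}\label{rearrange}
Let $\|f\|_2=1$, $N>0$, $0<\gamma<1$ and $2<r<2/(1-\gamma)$. Suppose that
\[ \sum_{m\in E}|\widehat{fd\sigma}(m)|^2\lesssim1+q\Big(\frac{\#E}N\Big)^\gamma
\quad\text{for all }E\subset\F^d. \]
Then $\|\widehat{fd\sigma}\|_{\ell^r}\lesssim1+q^{\frac12}N^{\frac1r-\frac12}$.
\end{lemma}
\begin{proof}
By the hypothesis and \eqref{plancherel}, the $t$-th largest value of
$|\widehat{fd\sigma}|^2$ is
\[ \lesssim t^{-1}+qt^{-1}\min\{1,(t/N)^\gamma\}. \]
Raise this to the power $r/2$ and sum over $t$. The first term contributes $O(1)$. The
second is decreasing in $t$, so its sum is at most its integral over $(0,\infty)$, which is
$\approx q^{r/2}N^{1-r/2}$.
\end{proof}

The next lemma holds for both types of surface. Put $\kappa=1$ if $n=1$, and $\kappa=1/3$
if $n\ge2$.

\begin{lemma}\label{local}
Let $\|f\|_2=1$ and $\mu=\|f\|_\infty^2$. Then for every $E\subset\F^d$,
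\[ \sum_{m\in E}|\widehat{fd\sigma}(m)|^2\lesssim1+q\Big(\frac{\#E}N\Big)^{\frac12},\qquad
N=\min\Big\{q^{n+\frac32},\ q^{n+1}\Big(\frac{q^n}\mu\Big)^\kappa\Big\}. \]
\end{lemma}
\begin{proof}
Denote the left side by $I$. By \eqref{plancherel} we may assume that $\#E\le N$. Put
$h(u)=\sum_{m\in E}\chi(-u\cdot m)$. Then $h(-u)=\overline{h(u)}$, $|h|\le\#E$, and
$\sum_u|h(u)|^2=q^d\#E$. For $z\in\F^d$ let
\[ g(z)=\sum_{m\in E}\widehat{fd\sigma}(m)\chi(z\cdot m)
=\frac1{\#S_j}\sum_{x\in S_j}f(x)h(x-z). \]
We have $I=(\#S_j)^{-1}\sum_{z\in S_j}\overline{f(z)}g(z)$ and $\sum_z|g(z)|^2=q^dI$. By the
Cauchy--Schwarz inequality,
\[ \#S_j\cdot I^2\le\sum_{z\in S_j}|g(z)|^2=q^{d-1}I+\sum_z(S_j(z)-q^{-1})|g(z)|^2. \]
Expand the last square as a sum over $x,y\in S_j$, and substitute $z=x+y-v$. With
$a_v(x)=f(x)h(x-v)$, this gives the identity of \cite[Section 3]{PX1}:
\begin{equation}\label{identity}
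\sum_z(S_j(z)-q^{-1})|g(z)|^2
=\frac1{(\#S_j)^2}\sum_v\sum_{x,y\in S_j}B_v(x,y)a_v(x)\overline{a_v(y)}.
\end{equation}
Note that $\sum_v\|a_v\|_{\ell^2}^2\approx q^{4n+1}\#E$. We use Lemma \ref{key} where it
applies and $\|B_v\|\le2q^n$ elsewhere, and obtain
\begin{equation}\label{quadratic}
I^2\lesssim I+q^{\frac12-n}\#E+q^{-5n}\sum_{t\in\{0,j,9j\}}J_t,\qquad
J_t=\sum_{v\in S_t}\|a_v\|_{\ell^2}^2.
\end{equation}
The second term equals $q^2\#E/q^{n+3/2}$, which is at most $q^2\#E/N$. To estimate the
third, write
\[ J_t=\sum_u|h(u)|^2\phi(u),\qquad\phi(u)=\sum_{x\in S_j}|f(x)|^2S_t(x-u). \]

Suppose that $n=1$. By Lemma \ref{decay}, $\phi(u)\le2q\mu$ for $u\ne0$, while
$\phi(0)\lesssim q^2$. Since $\#E\le q^{5/2}$, we get
\[ q^{-5}J_t\lesssim\mu q^{-1}\#E+q^{-3}(\#E)^2\lesssim q^2\#E/N. \]

Suppose that $n\ge2$. By Lemma \ref{decay}, $\phi=q^{-1}\#S_j+\phi_0$, where
\[ \|\phi_0\|_{\ell^2}\le2q^n\Big(\sum_{x\in S_j}|f(x)|^4\Big)^{\frac12}
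\lesssim\mu^{\frac12}q^{2n}. \]
Also $\sum_u|h(u)|^4\le q^d(\#E)^3$. The Cauchy--Schwarz inequality now gives
\[ q^{-5n}J_t\lesssim q^{-n}\#E+\mu^{\frac12}q^{\frac12-2n}(\#E)^{\frac32}
\le q^2\frac{\#E}N+q^2\Big(\frac{\#E}N\Big)^{\frac32}\le2q^2\frac{\#E}N. \]

In both cases \eqref{quadratic} yields $I^2\lesssim I+q^2\#E/N$, which proves the lemma.
\end{proof}

We now prove Theorem \ref{Main2}. Necessity is \eqref{necessary}. For sufficiency, we may
interpolate with $R^*(1\to\infty)\le1$ and use the nesting of the spaces $L^p(d\sigma)$. So
it is enough to treat the endpoint, which is given by
\[ \frac1r=\frac12-2\eps,\qquad\frac1p=\frac12-\frac\eps n,\qquad
\text{where }\eps=\frac1{2d+4}. \]
Since $2<r<4$, Lemmas \ref{rearrange} and \ref{local} give, for every $f$,
\begin{equation}\label{flat}
\|\widehat{fd\sigma}\|_{\ell^r}\lesssim\|f\|_2
+q^{\eps-2n\eps\kappa}\,\|f\|_2^{1-4\eps\kappa}\,\|f\|_\infty^{4\eps\kappa}.
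\end{equation}
Interpolation between \eqref{TS} and \eqref{plancherel} gives
\begin{equation}\label{tall}
\|\widehat{fd\sigma}\|_{\ell^r}\lesssim q^\eps\|f\|_2.
\end{equation}

Let $\|f\|_p=1$, and let $i_0$ be the largest integer with $2^{i_0p}\le q^n$. Split $f$
into the part $f_0$ where $|f|\le1$, the parts $f_i$ where $2^{i-1}<|f|\le2^i$ for
$1\le i\le i_0$, and the part $f_\infty$ where $|f|>2^{i_0}$. As $p>2$, we have
\[ \|f_i\|_2\lesssim2^{i(1-p/2)}=2^{-ip\eps/n}\quad(0\le i\le i_0),\qquad
\|f_\infty\|_2\lesssim q^{-\eps}. \]
By \eqref{tall}, the contribution of $f_\infty$ is $O(1)$. By \eqref{flat},
\[ \sum_{i=0}^{i_0}\|\widehat{f_id\sigma}\|_{\ell^r}\lesssim
\sum_{i=0}^{i_0}2^{-ip\eps/n}
+\sum_{i=0}^{i_0}\Big(\frac{2^{ip}}{q^n}\Big)^{\eps(2\kappa-1/n)}. \]
Both geometric sums are $O(1)$, because $2\kappa>1/n$ for every $n\ge1$. Theorem
\ref{Main2} follows.

\section{Proof of the $L^2$ estimate (Theorem \ref{Main1})}
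In this section $S_j$ is elliptic, so that $k=n-1$ and $d=2k+3$. For $A\subset S_j$ and
$E\subset\F^d$, let $\lambda(A,E)$ be the least constant such that
\[ \sum_{m\in E}|\widehat{fd\sigma}(m)|^2\le\lambda(A,E)\|f\|_2^2 \]
for all $f$ supported in $A$. We shall prove that
\begin{equation}\label{goal}
\lambda(S_j,E)\lesssim1+q\Big(\frac{\#E}{q^{(d+2)/2}}\Big)^{\frac12}.
\end{equation}
Theorem \ref{Main1} then follows from Lemma \ref{rearrange} with $r=(2d+4)/d$, since
$\ell^r$ norms decrease with $r$.

\subsection{Three dimensions}
Here $S_j$ contains no line. The following lemma is a weighted form of known additive
energy estimates; compare \cite{MT,KPV,KP}.

\begin{lemma}\label{energy}
Let $d=3$ and $a=\#A$. Then
\[ \lambda(A,E)\lesssim q^{-\frac12}\min\{a^{\frac12},\ q^{\frac12}+a/q\}^{\frac12}
(\#E)^{\frac12}. \]
\end{lemma}
\begin{proof}
Let $\mathcal J$ be the point-line incidence matrix of the projective plane over $\F$. Then
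$\mathcal J\mathcal J^*$ is $q$ times the identity plus the all-ones matrix. So $\mathcal J$
is the sum of a constant matrix with entries at most $1/q$ and a matrix of norm $q^{1/2}$.
A submatrix with at most $a$ rows and columns thus has norm at most $q^{1/2}+a/q$. It also
has norm at most $(2a)^{1/2}$, since its Gram matrix has diagonal entries at most $a$ and
other entries at most $1$. Let $\Gamma$ be the smaller of these two bounds.

Let $f$ be supported in $A$, with $\|f\|_2=1$. By orthogonality,
\[ \|\widehat{fd\sigma}\|_{\ell^4}^4\lesssim q^{-5}\sum_{x+y=z+w}|f(x)f(y)f(z)f(w)|. \]
The terms with $\{x,y\}=\{z,w\}$ contribute $O(q^4)$ to the sum. In the other terms use
$2|f(z)f(w)|\le|f(z)|^2+|f(w)|^2$ and the symmetry between $z$ and $w$. Since
$Q(x+y-z)=j+2\langle x-z,y-z\rangle$, these terms contribute at most
\[ \sum_z|f(z)|^2\sum_{\substack{x,y\ne z\\ \langle x-z,y-z\rangle=0}}|f(x)f(y)|. \]
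No three points of $S_j$ are collinear. So for fixed $z$ the vectors $x-z$ define distinct
projective points, and the vectors $y-z$ define distinct projective lines. The inner sum is
therefore $O(\Gamma q^2)$. We conclude that
$\|\widehat{fd\sigma}\|_{\ell^4}^4\lesssim\Gamma/q$, and the Cauchy--Schwarz inequality
finishes the proof.
\end{proof}

We can now prove \eqref{goal} for $d=3$, where it reads
\begin{equation}\label{three}
\lambda(S_j,E)\lesssim1+q^{-\frac14}(\#E)^{\frac12}.
\end{equation}
Let $\|f\|_2=1$. Write $f=f_1+f_2$, where $f_1$ is the part of $f$ on which $|f|>q^{1/4}$.
The support of $f_1$ has $O(q^{3/2})$ points, so Lemma \ref{energy} gives
\[ \sum_{m\in E}|\widehat{f_1d\sigma}(m)|^2\lesssim q^{-\frac14}(\#E)^{\frac12}. \]
For $f_2$, Lemma \ref{local} gives
\[ \sum_{m\in E}|\widehat{f_2d\sigma}(m)|^2\lesssim\|f_2\|_2^2
+\big(q^{-\frac14}\|f_2\|_2^2+q^{-\frac12}\|f_2\|_2\|f_2\|_\infty\big)(\#E)^{\frac12}. \]
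Since $\|f_2\|_2\le1$ and $\|f_2\|_\infty\le q^{1/4}$, this proves \eqref{three}.

\subsection{Reduction to three dimensions}
The next lemma is similar in spirit to the reduction of the even-dimensional distance
problem to the plane in \cite{PSX}.

\begin{lemma}\label{reduction}
Let $k\ge1$. There is a constant $C_d$ with the following property. Let $A\subset S_j$,
$b_0,b_1\ge0$ and $0<\gamma<1$. Suppose that every elliptic surface in $\F^3$ satisfies
\[ \lambda(A',E')\le b_0+b_1(\#E')^\gamma \]
for all $E'$ and all $A'$ with $\#A'\le C_d(1+q^{-k}\#A)$. Then
\[ \lambda(A,E)\lesssim b_0+b_1(1+q^{-k}\#E)^\gamma\quad\text{whenever }\#E\le q^{k+3}. \]
\end{lemma}
\begin{proof}
After a linear change of the variable $m$, we may replace $x\cdot m$ by
$\langle x,m\rangle$. Put $\tilde g(x)=\sum_mg(m)\chi(\langle x,m\rangle)$. By duality,
$\lambda(A,E)$ is the least constant such that
$\|A\tilde g\|_2^2\le\lambda(A,E)\|g\|_{\ell^2}^2$ for all $g$ supported in $E$.

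\emph{Step 1: a functional form of the hypothesis.} For any $g$ on $\F^3$ and any $A'$ as
in the statement,
\begin{equation}\label{functional}
\|A'\tilde g\|_2^2\lesssim b_0\|g\|_{\ell^2}^2
+b_1\|g\|_{\ell^1}^{2\gamma}\|g\|_{\ell^2}^{2-2\gamma}.
\end{equation}
This is a standard blocking argument. Let
$N=\lceil\|g\|_{\ell^1}^2/\|g\|_{\ell^2}^2\rceil$, list the values of $g$ by decreasing
modulus, and cut $g$ into consecutive blocks $g^{(1)},g^{(2)},\dots$ of length $N$. Then
$\|g^{(i+1)}\|_{\ell^2}\le N^{-1/2}\|g^{(i)}\|_{\ell^1}$, so
$\sum_i\|g^{(i)}\|_{\ell^2}\le2\|g\|_{\ell^2}$. Applying the hypothesis to each block gives
\eqref{functional}.

\emph{Step 2: random isotropic subspaces.} Let $W$ be a uniformly random totally isotropic
subspace of dimension $k$ in a non-degenerate space of dimension $e\ge2k+2$. Then
\begin{equation}\label{perp}
\mathbb P(u\in W^\perp)\lesssim q^{-k}\quad\text{for }u\ne0.
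\end{equation}
Indeed, by Witt's theorem this probability is the proportion of the non-zero vectors $u'$
with $Q(u')=Q(u)$ that lie in a fixed $W^\perp$. There are $\approx q^{e-1}$ such vectors.
At most $2q^{e-k-1}$ of them lie in $W^\perp$, since $Q$ is not identically zero there.

Now take $W$ in $\F^d$. Witt's theorem also gives
\begin{equation}\label{inside}
\mathbb P(u\in W)=\rho S_0(u)\quad\text{for }u\ne0,\qquad
\rho=\frac{q^k-1}{q^{d-1}-1}\le q^{-k-2},
\end{equation}
and $\mathbb P(x\in W^\perp)=\#(S_j\cap W^\perp)/\#S_j$ for every $x\in S_j$.

Fix $x\in A$ and condition on $x\in W^\perp$. Then $W$ is uniformly distributed in the
non-degenerate space $x^\perp$. Every $y\in S_j$ other than $\pm x$ has a non-zero component
in $x^\perp$. So by \eqref{perp}, the conditional expectation of $\#(A\cap W^\perp)$ is
$\lesssim1+q^{-k}\#A$. Call $W$ \emph{good} if
$\#(A\cap W^\perp)\le C_d(1+q^{-k}\#A)$. By Markov's inequality we can fix $C_d$ so that $W$
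is good with conditional probability at least $1/2$. Therefore
\begin{equation}\label{average}
\|A\tilde g\|_2^2\le2\,\mathbb E\Big[\frac{\mathbf 1_{W\text{ good}}}{\#(S_j\cap W^\perp)}
\sum_{x\in A\cap W^\perp}|\tilde g(x)|^2\Big].
\end{equation}

\emph{Step 3: slicing.} Fix a good $W$. Write $\F^d=W\oplus V_0\oplus W'$, where $W'$ is
totally isotropic and dual to $W$, and $V_0=(W\oplus W')^\perp$ has dimension three. Then
$W^\perp=W\oplus V_0$ and $S_j\cap W^\perp=W+S'$, where $S'=S_j\cap V_0$. The surface $S'$
is elliptic, since a line in $S'$ would give an affine subspace of dimension $k+1$ in $S_j$.
Let $A'\subset S'$ be the projection of $A\cap W^\perp$. For $t\in W'$ define a function on
$V_0$ by
\[ g_t(m_0)=\sum_{m_1\in W}g(m_1+m_0+t). \]
For $w\in W$ and $x_0\in V_0$ we have
$\tilde g(w+x_0)=\sum_t\chi(\langle w,t\rangle)\tilde g_t(x_0)$. By orthogonality in $w$,
the expression in brackets in \eqref{average} is at most $\sum_t\|A'\tilde g_t\|_2^2$, with
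norms taken on $S'$. Hence \eqref{functional} and H\"older's inequality give
\[ \|A\tilde g\|_2^2\lesssim b_0X_2+b_1X_1^\gamma X_2^{1-\gamma},\qquad
X_i=\mathbb E\sum_t\|g_t\|_{\ell^i}^2, \]
where the expectation is now over all $W$.

Let $g$ be supported in $E$, with $\|g\|_{\ell^2}=1$, so that $\|g\|_{\ell^1}^2\le\#E$. By
\eqref{perp},
\[ X_1\le\sum_{m,m'}|g(m)g(m')|\,\mathbb P(m-m'\in W^\perp)\lesssim1+q^{-k}\#E. \]
By \eqref{inside} and Lemma \ref{decay} for $S_0$,
\[ X_2=\sum_{m,m'}g(m)\overline{g(m')}\,\mathbb P(m-m'\in W)
\le1+\rho\,(q^{-1}\#E+2q^{k+1})\lesssim1, \]
because $\#E\le q^{k+3}$. This proves the lemma.
\end{proof}

Let $k\ge1$. By \eqref{three}, we may apply Lemma \ref{reduction} with $A=S_j$,
$b_0\approx1$, $b_1\approx q^{-1/4}$ and $\gamma=1/2$. For $\#E\le q^{k+3}$ we get
\[ \lambda(S_j,E)\lesssim1+q^{-\frac14-\frac k2}(\#E)^{\frac12}, \]
which is \eqref{goal}. For larger $E$, \eqref{goal} follows from \eqref{plancherel}. The
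proof of Theorem \ref{Main1} is complete.

\begin{corollary}\label{conditional}
If $R^*(2\to3)\lesssim1$ for elliptic surfaces in $\F^3$, then \eqref{conjecture} holds for
elliptic surfaces in every odd dimension.
\end{corollary}
\begin{proof}
The hypothesis gives $\lambda(A',E')\lesssim(\#E')^{1/3}$. For $k\ge1$, Lemma
\ref{reduction} and \eqref{plancherel} then give
$\lambda(S_j,E)\lesssim1+q(\#E/q^{k+3})^{1/3}$. Apply Lemma \ref{rearrange} with
$r=(2k+6)/(k+2)<3$.
\end{proof}

\section{Proofs of Theorem \ref{Main3} and Theorem \ref{Main4}}

\subsection{Proof of Theorem \ref{Main3}}
Let $d=2k+3$ with $k\ge1$. Fix non-empty sets $A$ and $E$, and put
\[ \lambda=\lambda(A,E),\qquad Y=q^{-2k-2}\,\#A\,(\#E)^2. \]
We claim that
\begin{equation}\label{weak}
\lambda^{k+4}\lesssim Y.
\end{equation}
We always have $\lambda\lesssim q$ by \eqref{plancherel}, and
$\lambda\lesssim q^{-2k-2}\#A\,\#E$ by the Cauchy--Schwarz inequality. There are four cases.
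\begin{itemize}
\item If $\#E\le q^k$, then $\lambda\lesssim1$ by \eqref{goal}, so
$\lambda^{k+4}\lesssim\lambda\lesssim Y$.
\item If $\#A\le q^k$, then
$\lambda^{k+4}\lesssim q^{k+2}(q^{-2k-2}\#A\,\#E)^2=q^{-k}\#A\cdot Y\le Y$.
\item If $\#A\ge q^k$ and $\#E\ge q^{k+3}$, then $Y\ge q^{k+4}\gtrsim\lambda^{k+4}$.
\item If $\#A\ge q^k$ and $q^k\le\#E\le q^{k+3}$, Lemma \ref{energy} allows us to use Lemma
\ref{reduction} with $b_0=0$, $b_1\approx q^{-1/2}(q^{-k}\#A)^{1/4}$ and $\gamma=1/2$. This
gives $\lambda^4\lesssim q^{-k}Y$, and we multiply by $\lambda^k\lesssim q^k$.
\end{itemize}
This proves \eqref{weak}. It follows that
\[ \sum_{m\in E}|\widehat{Ad\sigma}(m)|\le
\Big(\lambda\,\#E\,\frac{\#A}{\#S_j}\Big)^{\frac12}
\lesssim(\#E)^{\frac12+\frac1{k+4}}\Big(\frac{\#A}{\#S_j}\Big)^{\frac12+\frac1{2k+8}}. \]
So the extension operator is of restricted weak type $(p_0,r_0)$, where
\[ p_0=\frac{2k+8}{k+5},\qquad r_0=\frac{2d+10}{d+1}=\frac{d+3}{d+1}\,p_0'. \]
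Since $p_0<r_0$, Marcinkiewicz interpolation with $R^*(1\to\infty)\le1$ gives the strong
estimate on the line $r=\frac{d+3}{d+1}p'$ for all $r>r_0$. Larger $p$ follow by nesting,
and necessity is \eqref{necessary}.

\subsection{Proof of Theorem \ref{Main4}}
In this subsection $\langle\cdot,\cdot\rangle$ is the bilinear form of $Q'$, and $x'$
denotes the first $2n$ coordinates of $x$. We check that Section 3 applies with $P$ in place
of $S_j$, and with $P$ as the only exceptional set of vectors $v$.

We have $\#P=q^{2n}$. By Gauss sums, convolution with $P-q^{-1}$ has norm $q^n$. Also
$\#(P\cap(P+u))\le q^{2n-1}$ for $u\ne0$, and \eqref{TS} holds for $P$ by the Tomas--Stein
argument of \cite{MT}. It remains to prove the analogue of Lemma \ref{key}. For $x,y\in P$,
\begin{equation}\label{parab}
x+y-v\in P\iff2\langle x'-v',y'-v'\rangle=Q'(v')-v_d.
\end{equation}
If $v\notin P$, then after a translation $B_v$ is the matrix
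$\mathbf 1_{\langle x',y'\rangle=s}-q^{-1}$ on $\F^{2n}$, with $s\ne0$. Each row has squared
length at most $q^{2n-1}$. Two distinct rows are orthogonal unless their indices are
non-zero and proportional, in which case their inner product is $-q^{2n-2}$. The absolute
row sums of $B_vB_v^*$ are thus at most $2q^{2n-1}$, and $\|B_v\|\lesssim q^{n-1/2}$. So
Lemma \ref{local} and the proof of Theorem \ref{Main2} apply to $P$. This gives the first
assertion.

Now let $d=3$ and let $Q'$ be anisotropic. Lemma \ref{energy} holds for $P$, with one change
in the treatment of the quadruples with $\{x,y\}\ne\{z,w\}$. We use
$2|f(x)f(z)|\le|f(x)|^2+|f(z)|^2$ and the symmetry $(x,y,z,w)\mapsto(z,w,x,y)$. By
\eqref{parab}, these quadruples contribute at most
\[ \sum_x|f(x)|^2\sum_{\substack{y,\ w\ne x\\ \langle x'-w',y'-w'\rangle=0}}|f(y)f(w)|. \]
For fixed $x$, the inner sum runs over incidences between the points $y'$ and the lines
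through $w'$ perpendicular to $x'-w'$. These lines are distinct. For if $w_1$ and $w_2$ gave
the same line, then $w_1'-w_2'$ would be orthogonal to both $x'-w_1'$ and $x'-w_2'$, hence
isotropic, hence zero. So the inner sum is again $O(\Gamma q^2)$. The proof of \eqref{three}
now applies to $P$, and Lemma \ref{rearrange} gives $R^*(2\to10/3)\lesssim1$.

\end{document}
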